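\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\td}{\,\mathrm{d}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
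\DeclareMathOperator{\pr}{pr}

\title{Schr\"odinger models associated to spherical nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an irreducible unitary representation of a real simple Lie group has finite length on a minimal parabolic subgroup if and only if its nilpotent orbit is spherical.

Every such representation has a Schr\"odinger model. It is realized on vector valued $L^2$-functions of as many variables as its Gelfand--Kirillov dimension, and the Lie algebra acts by differential operators. The number of components is computed from the wave front cycle.

Both results follow from a finite length criterion and a multiplicity formula for a larger class of parabolic subgroups. This class contains all parabolic subgroups of symplectic groups and of groups of Hermitian type.
\end{abstract}

\tableofcontents

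\section{Introduction}

The Weil representation and the minimal representation of $O(p,q)$ have realizations on $L^2$-spaces, called Schr\"odinger models, with three useful features:
\begin{itemize}
\item the number of variables is the Gelfand--Kirillov dimension,
\item a minimal parabolic subgroup acts by explicit formulas, with finitely many irreducible summands,
\item the whole Lie algebra acts by differential operators.
\end{itemize}
In this article we determine all representations with such a model. Let $\pi$ be any irreducible unitary representation of a real simple Lie group, and let $\OO$ be the complex nilpotent orbit attached to its annihilator. We show that
\begin{itemize}
\item $\pi$ has finite length on a minimal parabolic subgroup if and only if $\OO$ is spherical (Theorem \ref{thm:Length}),
\item for a large class of parabolic subgroups $Q$, the restriction $\pi|_Q$ has finite length if and only if $Q_\C$ has an open orbit in $\OO$ (Theorem \ref{thm:Length}),
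\item the multiplicities are obtained by counting points of the wave front cycle (Theorems \ref{thm:Branching} and \ref{thm:Model}),
\item $\pi$ has a Schr\"odinger model whenever $\OO$ is spherical (Theorems \ref{thm:Model} and \ref{thm:Lagrangian}).
\end{itemize}

Our starting point is the work of Hilgert, Kobayashi, Mano and M\"ollers \cite{HKMM}. Their orthogonal polynomials are $K$-finite vectors in the model of the minimal representation of $O(p,q)$ on an isotropic cone \cite{KO,KM}, and their fourth order operator comes from a Casimir element. Kobayashi's programme \cite{Kob} takes models of this kind as the basis for analysis on small representations. It is therefore natural to ask which representations have one.

Such models have been constructed family by family: for highest weight modules \cite{VR}, for minimal representations \cite{KS,Tor,HKM,Fra}, for representations attached to Jordan algebras and Jordan pairs \cite{DS,MS}, and for certain spherical orbits of $SL(n,\R)$ \cite{Sab}. The closest general results known to us belong to the theory of rank of Howe, Li and Salmasian \cite{How,Li,Sal}, which He \cite{He} related to associated varieties. For $Spin(n,1)$ all restrictions to a parabolic subgroup were computed in \cite{LOY}. Theorem \ref{thm:Length} is a counterpart of Kirillov's conjecture for $GL(n)$, proved over $\R$ by Baruch \cite{Bar}. The multiplicity formula is an archimedean relative of a theorem of M{\oe}glin and Waldspurger \cite{MW}. For criteria concerning reductive subgroups see \cite{Kit} and the references there.

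Our proofs use no classification of representations. The main step is an a priori estimate: away from a hypersurface in the spectrum, derivatives along a parabolic subgroup control all derivatives, uniformly in a scaling parameter. This allows us to compute the same trace in two ways. We borrow the induction along Heisenberg subgroups and the idea of Lemma \ref{lem:Rank} from \cite{How,Sal}, Kazhdan's filtration from the theory of Slodowy slices \cite{GG}, and the use of rescaled operators from \cite{BV,NV}.

We do not construct new representations. We also leave open whether Theorem \ref{thm:Length} holds for every parabolic subgroup of every simple group.

Notation: $\UU(\fg)$ is the complex enveloping algebra, $\UU_D(\fg)$ its standard filtration, and $\|\cdot\|_1$ the trace norm.

\section{Statement of the main theorems}

Let $G$ be a connected non-compact simple Lie group with finite center, and $(\pi,\HH)$ a non-trivial irreducible unitary representation with smooth vectors $\HH^\infty$. We identify $\fg^*$ with $\fg$ by the Killing form. Let $I\subset\UU(\fg)$ be the annihilator of $\pi$. The zero set of $\gr I$ is the closure of one nilpotent orbit $\OO\subset\fg_\C$, and $\dim\OO=2d$, where $d=d(\pi)$ is the Gelfand--Kirillov dimension of $\pi$ (see \cite{Vog}).

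For an integrable function $\varphi$ on a subspace of $\fg$ and $t>0$ put
\[
\pi_t(\varphi):=\int\varphi(X)\pi(\exp tX)\td X,\qquad \widehat\varphi(\xi):=\int\varphi(X)e^{i\langle\xi,X\rangle}\td X.
\]
By Barbasch and Vogan \cite{BV},
\begin{equation}\label{eq:BV}
\lim_{t\to0}t^d\tr\pi_t(\varphi)=\int\widehat\varphi\td\beta_\pi\qquad(\varphi\in C_c^\infty(\fg)),
\end{equation}
where $\beta_\pi=\sum m_{\mathcal O}\beta_{\mathcal O}\ne0$. The sum runs over the $G$-orbits $\mathcal O$ in $\OO\cap\fg$, and $\beta_{\mathcal O}$ is the Liouville measure, normalized with the factor $(2\pi)^{-d}/d!$. Unitarity gives $m_{\mathcal O}\geq0$. The measure $\beta_\pi$ is the \emph{wave front cycle}. We put $m_\pi(\xi):=m_{\mathcal O}$ for $\xi\in\mathcal O$, and $m_\pi(\xi):=0$ for $\xi\notin\OO$. The same notation is used for a finite length unitary representation of a reductive group whose constituents have equal Gelfand--Kirillov dimension.

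Suppose $h$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\fg$, and the eigenspace decomposition of $\ad h$ is $\fg=\fg_{-2}\oplus\cdots\oplus\fg_2$. We call the parabolic subgroup $P=LU$ with $\fl=\fg_0$ and $\fu=\fg_1\oplus\fg_2$ \emph{of height two}. Write $\fl=\fg'\oplus\fc$, where $\fg'$ is the sum of the non-compact simple ideals of $\fl$ which centralize $\fg_2$, and $\fc$ is the complementary ideal.

Parabolic subalgebras \emph{of Jacobi type} are defined recursively. They are $\fg$ itself and the subalgebras $\fq'\oplus\fc\oplus\fu$, where $\fq'$ is a sum of subalgebras of Jacobi type of the simple ideals of $\fg'$.

\begin{example}\label{ex:Jacobi}
\begin{enumerate}
\item[(1)] Let $P_0=M_0A_0N$ be a minimal parabolic subgroup and $\gamma$ the highest restricted root. For $h=\gamma^\vee$ the space $\fg_2$ is the root space $\fg(\gamma)$, and $\fg'$ contains every non-compact simple ideal of $\fl$. Hence $P_0$ is of Jacobi type.
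\item[(2)] If the restricted root system is $C_n$ or $BC_n$, the elements $h=\sum_{i\le j}(2e_i)^\vee$ show that every parabolic subgroup is of Jacobi type. This covers all groups of Hermitian type, $Sp(p,q)$, $Sp(n,\C)$ and all groups of real rank one.
\end{enumerate}
\end{example}

The orbit $\OO$ is \emph{spherical} if a Borel subgroup has an open orbit in it. By Panyushev \cite{Pan} this is equivalent to $(\ad\xi)^4=0$ for $\xi\in\OO$.

\begin{theorem}[Finite length]\label{thm:Length}
Let $Q$ be a parabolic subgroup of Jacobi type. Then $\pi|_Q$ is a finite direct sum of irreducible representations if and only if $Q_\C$ has an open orbit in $\OO$. For $Q=P_0$ this holds if and only if $\OO$ is spherical.
\end{theorem}

For $P$ of height two let $\Omega\subset\fg_{-2}$ be the union of the open $L$-orbits, and put
\[
n_j:=\dim\fg_j,\qquad c:=n_2+\tfrac12n_1.
\]
Every $f\in\Omega$ lies in an $\mathfrak{sl}_2$-triple with $h$. Its stabilizer $M_f\subset L$ is reductive, and $\langle f,[\cdot,\cdot]\rangle$ is a symplectic form on $\fg_1$. Let $\widetilde M_f$ be the metaplectic cover, and $\omega_f$ the Schr\"odinger--Weil representation of $\widetilde M_f\ltimes U$ on which $\fg_2$ acts by $if$.

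\begin{theorem}[Branching law]\label{thm:Branching}
Let $P$ be of height two.
\begin{enumerate}
\item[\textup{(1)}] If $\Omega\not\subset\overline\OO$, then $\pi|_P$ is irreducible. If $\Omega\subset\overline\OO$, then
\begin{equation}\label{eq:Mackey}
\pi|_P\cong\bigoplus_{f\in L\backslash\Omega}\Ind_{M_fU}^P(\sigma_f\otimes\omega_f)
\end{equation}
with unitary representations $\sigma_f$ of $\widetilde M_f$.
\item[\textup{(2)}] Suppose $\Omega\subset\overline\OO$ and $P_\C$ has an open orbit in $\OO$. Then each $\sigma_f$ has finite length, and all its constituents have Gelfand--Kirillov dimension $d-c$. For $\nu\in\fm_f$ with $\dim M_f\nu\geq2(d-c)$ we have
\begin{equation}\label{eq:Mult}
m_{\sigma_f}(\nu)=\sum_{\xi\in f+\nu+\fu}m_\pi(\xi),
\end{equation}
where only finitely many terms are non-zero.
\item[\textup{(3)}] If $\Omega\subset\OO$, then $\dim\sigma_f=m_\pi(f)$.
\end{enumerate}
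\end{theorem}

Part (1) is essentially the theory of rank. The new information is in (2) and (3).

Next take $h=\gamma^\vee$, so that $\Omega=\fg(-\gamma)\setminus\{0\}$ and $N=N'U$ with $\fn'=\fn\cap\fg'$. A \emph{cascade} of $\fg$ is either empty or a set of roots $S=\{\gamma\}\cup S'$, where $S'$ is a union of cascades of the simple ideals of $\fg'$. These are the initial parts of Kostant's cascade. Put
\[
\Lambda_S:=\sum_{\alpha\in S}\bigl(\fg(-\alpha)\setminus\{0\}\bigr),\qquad d_\emptyset:=0,\qquad d_S:=c+d_{S'}.
\]
For $\lambda\in\Lambda_S$ define a representation of $N$ by $\rho_0=1$ and $\rho_{f+\lambda'}=\omega_f\otimes\rho_{\lambda'}$. Over several simple ideals we add the numbers $d_S$ and take tensor products. The $\rho_\lambda$ are irreducible and pairwise inequivalent.

\begin{theorem}[Schr\"odinger model]\label{thm:Model}
Suppose $\OO$ is spherical. There is a cascade $S$ with $d_S=d$ and the following properties.
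\begin{enumerate}
\item[\textup{(1)}] For $\lambda\in\Lambda_S$ the number $r(\lambda):=\sum_{\xi\in\lambda+\fn}m_\pi(\xi)$ is a non-negative integer, and
\begin{equation}\label{eq:N}
\pi|_N\cong\int^\oplus_{\Lambda_S}\rho_\lambda\otimes\C^{r(\lambda)}\td\lambda.
\end{equation}
\item[\textup{(2)}] The group $M_0A_0$ has finitely many orbits on $\Lambda_S$. The restriction $\pi|_{P_0}$ is the sum over these orbits of $\Ind_{R_\lambda N}^{P_0}(\sigma_\lambda\otimes\rho_\lambda)$, where $\sigma_\lambda$ is a projective unitary representation of dimension $r(\lambda)$ of the stabilizer $R_\lambda$.
\item[\textup{(3)}] The Hilbert space \eqref{eq:N} can be identified with $\bigoplus_jL^2(\Xi_j,\C^{r_j})$, where the $\Xi_j\subset\R^d$ are finitely many disjoint open sets and the $r_j$ are values of $r$, in such a way that
\[
\bigoplus_jC_c^\infty(\Xi_j,\C^{r_j})\subset\HH^\infty\subset\bigoplus_jC^\infty(\Xi_j,\C^{r_j})
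\]
and $\fg$ acts on each $\Xi_j$ by differential operators with smooth matrix coefficients.
\end{enumerate}
\end{theorem}

In the presence of an abelian nilradical there is a model which needs no coordinates.

\begin{theorem}[Lagrangian model]\label{thm:Lagrangian}
Let $\fg=\overline\fv\oplus\fl\oplus\fv$ be the grading of a parabolic subalgebra with abelian nilradical $\fv$, and suppose $\Xi:=\OO\cap\overline\fv\neq\emptyset$. Then $\Xi$ is a Lagrangian submanifold of $\OO\cap\fg$, and $\pi$ is realized on the $L^2$-sections of an $L$-equivariant vector bundle over $\Xi$ whose rank at $\xi$ is $m_\pi(\xi)$. The subspaces $\fv$, $\fl$ and $\overline\fv$ act by differential operators of order at most $0$, $1$ and $2$.
\end{theorem}

\section{Proofs of the main theorems}

We first show that an open orbit is necessary. Then we prove Theorem \ref{thm:Branching}, from which the other theorems follow.

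The first lemma combines semi-invariant operators as in \cite{DM} with an argument of the type used in \cite{VK}.

\begin{lemma}\label{lem:Necessary}
Let $Q$ be a parabolic subgroup which is conjugate to its opposite. If $\pi|_Q$ has finite length $\ell$, then $Q_\C$ has an open orbit in $\OO$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n\in\UU(\fg)/I$ be linearly independent $Q_\C$-semi-invariants with the same character $\chi$. The operator $\mathbf a=(a_i):\HH^\infty\to\HH^n$ is closable. Write the polar decomposition of its closure as $(u_i)|\mathbf a|$. By uniqueness, $\pi(q)u_i\pi(q)^{-1}=\chi(q)|\chi(q)|^{-1}u_i$ for $q\in Q$. The $u_i$ are linearly independent, because $a_i=u_i|\mathbf a|$. They intertwine two representations of length $\ell$, so $n\le\ell^2$.

Take $G_\C$ simply connected. As a $G_\C$-module, $\C[\overline\OO]$ is a direct summand of $\UU(\fg)/I$. Hence its spaces of $Q_\C$-semi-invariants have dimension at most $\ell^2$. The sum of these spaces is $(\C[\overline\OO]\otimes\mathcal R)^{G_\C}$, where $\mathcal R$ is the ring of sections of all line bundles on $G_\C/Q_\C$. Since $\C[\OO]$ is finite over $\C[\overline\OO]$, the ring $(\C[\OO]\otimes\mathcal R)^{G_\C}$ is a finite graded module over this sum. Thus, if $\OO=G_\C/H$ with $H$ the stabilizer of $\xi$, the spaces of $H$-invariant sections of line bundles on $G_\C/Q_\C$ have bounded dimension.

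Suppose there is no open orbit. By Rosenlicht's theorem there is a non-constant $H$-invariant rational function on $G_\C/Q_\C$. Write it as $s_1/s_2$, where $s_2$ defines its polar divisor. Then $s_1$ and $s_2$ are $H$-semi-invariant with a common character $\theta$.

Let $T$ be a maximal torus of $H$. A Chevalley involution which inverts $T$ preserves the Levi subgroup $Z(T)$ and each of its nilpotent orbits. Composing it with an element of $Z(T)$, we get an automorphism which fixes $\xi$ and inverts $T$. It acts on $G_\C/Q_\C$, since $Q$ is conjugate to its opposite. It transforms $s_2$ into a semi-invariant $s_3$ whose character $\theta'$ equals $\theta^{-1}$ on $T$. So $\theta\theta'$ has finite order. For each multiple $n$ of this order, the sections $s_1^js_2^{n-j}s_3^n$ ($0\le j\le n$) are $H$-invariant and linearly independent. This is a contradiction.
\end{proof}

Now let $P$ be of height two, and let $E$ be the spectral measure of $\pi|_{\exp\fg_2}$ on $\fg_{-2}$. Put
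\[
z(\eta):=\det\bigl((\ad\eta)^2:\fg_2\to\fg_{-2}\bigr)\qquad(\eta\in\fg_{-2}).
\]
This polynomial has degree $k=2n_2$, and it is non-zero exactly on the open $L_\C$-orbit. We view it both as a $P$-semi-invariant element of $\UU(\fg_2)$ and as the function $z(\xi)=z(\xi_{-2})$ on $\fg_\C$. We use Moore's theorem \cite{Moo}: in a unitary representation of a semisimple group, a vector fixed by a unipotent subgroup is fixed by the normal subgroup it generates. In particular $E(\{0\})=0$.

\begin{lemma}\label{lem:Rank}
If $\Omega\subset\overline\OO$, then $E(\Omega)=1$. Otherwise $E(\Omega)=0$, and $\pi$ is irreducible on the connected subgroup with Lie algebra $\fc\oplus\fu$.
\end{lemma}

\begin{proof}
Complete $0\ne y\in\fg_{-2}$ to a triple $(x,h',y)$ with $x\in\fg_2$ and $h'\in\fg_0$. Let $\fg_j^i$ be the $i$-eigenspace of $\ad h'$ in $\fg_j$. By $\mathfrak{sl}_2$-theory,
\[
\fg_2=\fg_2^2\oplus\fg_2^1\oplus\fg_2^0,\qquad \fg_0=\fg_0^1\oplus\fg_0^0\oplus\fg_0^{-1},\qquad [\fg_0,y]=\fg_{-2}^{-2}\oplus\fg_{-2}^{-1}.
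\]
Put $\fu':=\fg_2^2\oplus\fg_2^1\oplus\fg_0^1$, and let $\fs$ be generated by $\fg_2^0$ and $\fg_{-2}^0$. Then $\fs$ is the sum of the simple ideals of $\fg_{-2}^0\oplus\fg_0^0\oplus\fg_2^0$ on which $\ad h\neq0$. It normalizes $\fu'$ and centralizes $\fg_2^2$.

Let $\Omega'\subset\fg_{-2}^{-2}$ be the set of real points of the orbit of $y$ under the centralizer of $h'$ in $L_\C$. It is open. Each $\eta\in\Omega'$ defines a symplectic form on $\fg_2^1\oplus\fg_0^1$ with Lagrangian subspace $\fg_2^1$, and so a Schr\"odinger--Weil representation $\omega'_\eta$. By the Stone--von Neumann theorem, the part of $\HH$ whose $\fg_2^2$-spectrum lies in $\Omega'$ is
\begin{equation}\label{eq:Peirce}
\int^\oplus_{\Omega'}\sigma'_\eta\otimes\omega'_\eta,
\end{equation}
where $\sigma'_\eta$ is a unitary representation of a connected group with Lie algebra $\fs$. The $\fg_2$-spectrum of $\omega'_\eta$ is $\exp(\fg_0^1)\eta$, which is a graph over $\eta+\fg_{-2}^{-1}$. The factor $\sigma'_\eta$ shifts it in the remaining direction $\fg_{-2}^0$. So for $Y':=\exp(\fg_0^1)\Omega'$, the range of $E(Y')$ is obtained from \eqref{eq:Peirce} by taking the $\exp\fg_2^0$-fixed vectors in each $\sigma'_\eta$. By Moore's theorem these are fixed by $\exp\fs$.

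The set $Y'$ consists of the real points of a dense open subset of $L_\C y$. Put $Y:=L_\C y\cap\fg_{-2}$. Since $E$ is quasi-invariant under $L$, we have $E(Y)=E(Y')$.

Now suppose $E(\Omega)\ne1$. There are finitely many $L$-orbits in $\fg_{-2}$, so we can choose $y\notin\Omega$ with $E(Y)\neq0$. Then $y\neq0$, and there is $0\neq X\in\fg_{-2}^0$. As $\fg$ is simple and $X$ commutes with $\fg_{-2}\oplus\fg_{-1}\oplus\fg'$, the $(\fc\oplus\fu)$-module generated by $X$ is $\fg$. Hence $\fs$ and $\fc\oplus\fu$ generate $\fg$. The projection $E(Y)$ commutes with $\exp\fs$ and $P$, so $E(Y)=1$. Thus $E(\Omega)=0$ and $z\in I$, whence $\Omega\not\subset\overline\OO$. Moreover $\exp\fs$ now acts only through the $\omega'_\eta$, that is, inside the von Neumann algebra of $\exp\fu'$. Since $\fu'\subset\fc\oplus\fu$, the irreducibility follows.

Conversely, suppose $\Omega\not\subset\overline\OO$. For $\xi\in\overline\OO$ we have $\xi_{-2}=\lim_{s\to0}s^2\Ad(s^h)\xi\in\overline\OO$. So $z$ vanishes on $\overline\OO$, and $z^n\in\gr I$ for some $n$. No element of lower degree has the $h$-weight of $z^n$. Hence $z^n\in I$ and $E(\Omega)=0$.
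\end{proof}

Together with Mackey's theory this proves Theorem \ref{thm:Branching}\,(1).

Fix $f\in\Omega$, write $M=M_f$, and let $\pr:\fg\to\fp^*=\fg/\fu$ be the projection. We have $\fg_{-1}=[\fg_1,f]$ and $\fg_0=\fm\oplus\fm^\perp$ with $\fm^\perp=[\fg_2,f]$. For $X\in\fg_2$, $w\in\fg_1$ and $\nu\in\fm$,
\begin{equation}\label{eq:Uaction}
\exp(X+w)(f+\nu)\equiv f+[w,f]+\bigl(\nu+\tfrac12[w,[w,f]]+[X,f]\bigr)\pmod\fu.
\end{equation}
Therefore $(p,\nu)\mapsto p(f+\nu)$ defines an isomorphism
\begin{equation}\label{eq:Slice}
P\times_M\fm\cong\{\xi\in\fp^*:\xi_{-2}\in Lf\},
\end{equation}
and the same holds over $\C$. Note that $\dim P/M=2c$. For an $M$-invariant measure $\beta$ on $\fm$ which is a combination of Liouville measures of orbits $M\nu$, let $\Ind\beta$ be the same combination of the Liouville measures of the coadjoint orbits $P(f+\nu)$.

\emph{Until the end of the proof of Theorem \ref{thm:Branching} we assume that $\Omega\subset\overline\OO$ and that $P_\C$ has an open orbit in $\OO$.} On this orbit the moment map $\pr$ is a finite symplectic covering of a coadjoint orbit. Any $\xi\in\OO$ with $\dim P_\C\pr(\xi)\geq2d$ lies in the open orbit.

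\begin{lemma}\label{lem:Finite}
The map $\pr:\overline\OO\to\fp_\C^*$ is finite over $\{z\ne0\}$. Further, there is $N_0$ such that for every $D$, every $a\in\UU_D(\fg)$ and all large $n$,
\begin{equation}\label{eq:Relation}
az^n\in I+\sum_{j\le N_0}\UU_j(\fg)\,\UU_{D+nk-j}(\fp).
\end{equation}
\end{lemma}

\begin{proof}
We work over $\C$. By \eqref{eq:Slice}, the map in question is induced from $\mu:Z\to\fm$, where $Z=\overline\OO\cap(f+\fm+\fu)$. The variety $Z$ has a dense $M$-orbit, and this orbit is a finite cover of an adjoint orbit. The boundary of an adjoint orbit has codimension at least two. Hence the regular functions on the cover form a finite $\C[\fm]$-module. They contain $\C[Z]$, so $\mu$ is finite.

Consequently $(S(\fg)/\gr I)[z^{-1}]$ is generated as an $S(\fp)[z^{-1}]$-module by the polynomials of degree at most some $N_0$. To prove \eqref{eq:Relation} we may assume that $a$ has $h$-weight $w$. We use induction on $2D-w$, noting that $a=0$ if this number is negative. Express a multiple of the symbol of $a$ by a power of $z$ in terms of the generators, homogeneously in degree and weight, and lift. This shows that $az^n-a'$ lies in the right hand side of \eqref{eq:Relation} for some $a'\in\UU_{D+nk-1}(\fg)$ of weight $w+2nk$. For $a'$ the induction parameter is $2D-w-2$. Multiplying by a further power of $z$ finishes the proof.
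\end{proof}

Let $\Delta=-\sum X_i^2$ be Nelson's Laplacian. On an irreducible representation it is a constant plus twice the Casimir operator of a maximal compact subgroup $K$, and $\fg$ shifts highest weights of $K$-types by a bounded amount. This has two consequences. First, each $tX$ ($X\in\fg$) is an operator of order one for the norms
\[
\|v\|_{s,t}:=\|(1+t^2\Delta)^{s/2}v\|,
\]
uniformly in $0<t\le1$. Second, let $\HH_t$ be the spectral subspace where $\Delta\le t^{-2}$, and let $v\neq0$ be $K$-finite. For small $t$ the space $\HH_t$ contains $\UU_D(\fg)v$ whenever $D\le\kappa/t$, where $\kappa>0$ depends only on the group.

By the Banach--Steinhaus theorem, \eqref{eq:BV} remains true if $\varphi$ is replaced on the left by a family $\varphi_t\to\varphi$ in $C_c^\infty(\fg)$. In particular $t^d\|\pi_t(\varphi)\|_{HS}^2\to\int|\widehat\varphi|^2\td\beta_\pi$. If $\varphi\geq0$ has integral one and support in $\{|X|\le\frac12\}$, then $\|\pi_t(\varphi)u\|\geq\frac12\|u\|$ on $\HH_t$. Hence $\dim\HH_t\le4\|\pi_t(\varphi)\|_{HS}^2$. The Hilbert polynomial of $\UU_D(\fg)v$ has leading coefficient at least $1/d!$, and $\beta_\pi$ is homogeneous. We obtain
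\begin{equation}\label{eq:Weyl}
\|(1+t^2\Delta)^{-d-1}\|_1=O(t^{-d}),\qquad\beta_\pi(\{|\xi|\le1\})\geq\kappa',
\end{equation}
with $\kappa'>0$ depending only on the group. The same argument applies to $\widetilde M$.

Now choose $\varphi_j\in C_c^\infty(\fg_j)$ for $j=0,1$, and a Schwartz function $\varphi_2$ on $\fg_2$ with $\chi:=\widehat\varphi_2\in C_c^\infty(\Omega)$. Put
\[
\chi_t:=\pi_t(\varphi_2)=\int\chi(t\eta)\td E(\eta),\qquad B_t:=\chi_t\,\pi_t(\varphi_1)\,\pi_t(\varphi_0).
\]
Let $b(\xi):=\chi(\xi_{-2})\widehat\varphi_1(\xi_{-1})\widehat\varphi_0(\xi_0)$ be the corresponding function on $\fp^*$. The next lemma is the a priori estimate.

\begin{lemma}\label{lem:Estimate}
The operator $\chi_t$ maps $P$-smooth vectors into $\HH^\infty$. Further, $\|B_t\|_1=O(t^{-d})$ as $t\to0$, and
\[
\lim_{t\to0}t^d\tr B_t=\int b\circ\pr\td\beta_\pi.
\]
\end{lemma}

\begin{proof}
Let $v$ be $P$-smooth, and view it as a distribution vector for $G$. Let $|v|_{D,t}$ be the maximum of $\|(tY_1)\cdots(tY_j)v\|$ over $j\le D$ and $Y_i$ in a basis of $\fp$. We claim that for all $\chi\in C_c^\infty(\Omega)$ and integers $s\geq0$ there are $C$ and $D$ with
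\begin{equation}\label{eq:Apriori}
\|\chi_tv\|_{s,t}\le C|v|_{D,t}\qquad(0<t\le1).
\end{equation}
This is clear for $s=0$. Fix an integer $e>N_0/2$ and apply \eqref{eq:Relation} to $1,\Delta,\dots,\Delta^e$. Modulo $I$ we get
\[
(1+t^2\Delta)^e(t^kz)^n\equiv\sum_i(t^{j_i}a_i)(t^{D_i}u_i),
\]
with $a_i\in\UU_{j_i}(\fg)$, $j_i<2e$ and $u_i\in\UU_{D_i}(\fp)$. Since $z$ has no zeros in $\Omega$, we can write $\chi_t=(t^kz)^n\chi'_t$ with $\chi'\in C_c^\infty(\Omega)$. Hence
\[
\|\chi_tv\|_{s+1,t}\le C\sum_i\|t^{D_i}u_i\chi'_tv\|_{s,t}.
\]
Now $\fu$ commutes with $\chi'_t$, and $\fl$ acts on $\fg_{-2}$ by linear vector fields. So $u_i\chi'_t$ is a finite sum of terms $\chi''_tu$, where $\chi''\in C_c^\infty(\Omega)$ and $u\in\UU_{D_i}(\fp)$ do not depend on $t$. This proves \eqref{eq:Apriori} by induction.

In the coordinates $\exp(tX_2)\exp(tX_1)\exp(tX_0)$ on $P$, the right invariant vector fields $tY$ have coefficients which are polynomial in $X_1,X_2$ and smooth in $X_0$, uniformly for small $t$. Integration by parts gives $|B_tv|_{D,t}\le C_D\|v\|$. Apply \eqref{eq:Apriori} with a cut-off function equal to $1$ on the support of $\chi$. We find that $(1+t^2\Delta)^sB_t$ is uniformly bounded for each $s$. By \eqref{eq:Weyl},
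\begin{equation}\label{eq:TraceNorm}
\|B_t\|_1+\|tXB_t\|_1=O(t^{-d})\qquad(X\in\fg).
\end{equation}

Let $\psi\in C_c^\infty(\fg)$ have integral one and let $\varepsilon>0$. For fixed $X_j\in\fg_j$, formula \eqref{eq:BV} gives
\[
t^d\tr\bigl(\pi_{\varepsilon t}(\psi)\,\pi(e^{tX_2}e^{tX_1}e^{tX_0})\bigr)\to\int\widehat\psi(\varepsilon\xi)e^{i\langle\xi,X_0+X_1+X_2\rangle}\td\beta_\pi(\xi).
\]
The left side is bounded by $t^d\|\pi_{\varepsilon t}(\psi)\|_1$, which is $O(1)$ by \eqref{eq:Weyl} and integration by parts. By dominated convergence,
\[
t^d\tr\bigl(\pi_{\varepsilon t}(\psi)B_t\bigr)\to\int\widehat\psi(\varepsilon\xi)\,b(\pr\xi)\td\beta_\pi(\xi).
\]
By \eqref{eq:TraceNorm} we have $t^d\|(1-\pi_{\varepsilon t}(\psi))B_t\|_1\le C\varepsilon$. Finally, $b\circ\pr$ decreases rapidly on $\overline\OO\cap\fg$, because $\pr$ is finite over $\{z\neq0\}$. Let $\varepsilon\to0$.
\end{proof}

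We now compute the same limit in an induced representation.

\begin{lemma}\label{lem:Trace}
Let $\sigma\subset\sigma_f$ have finite length, with all constituents of Gelfand--Kirillov dimension $d'$. Put $\tau:=\Ind_{MU}^P(\sigma\otimes\omega_f)$. Then
\[
\lim_{t\to0}t^{c+d'}\tr(B_t|_\tau)=\int b\td(\Ind\beta_\sigma).
\]
\end{lemma}

\begin{proof}
Conjugation by $t^{-h/2}\in L$ turns $B_t|_\tau$ into $\tau_1(\varphi_2)\tau_{\sqrt t}(\varphi_1)\tau_t(\varphi_0)$. Realize $\tau$ on sections over $L/M$. At the point $xM$ the first factor acts by $\chi(xf)$. The second acts on $\omega_f$ by the operator $W_{x,t}$ with Weyl symbol $w\mapsto\widehat\varphi_1(\sqrt t\,x[w,f])$ on $\fg_1$. The product has a smooth, compactly supported kernel with values in trace class operators. Integrating over the diagonal, we get for small $t$
\[
\tr(B_t|_\tau)=t^{-n_2}\int_{L/M}\chi(xf)\tr\sigma_t(\psi_{x,t})\td x,
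\]
\[
\psi_{x,t}(Y):=\varphi_0(xY)\,j_t(Y)\tr\bigl(W_{x,t}\,\omega_f(\exp tY)\bigr)\qquad(Y\in\fm).
\]
Here $j_t$ is a Jacobian which tends to $1$ smoothly.

The Weyl symbol of $\mathrm d\omega_f(Y)$ is $iq_Y$, where $q_Y(w)=\frac12\langle[w,[w,f]],Y\rangle$. By Mehler's formula \cite{Hor}, for small $Y\in\mathfrak{sp}(\fg_1)$ the symbol of $\omega_f(\exp Y)$ is
\[
\det(\cosh(Y/2))^{-1/2}\exp\bigl(iq_{2\tanh(Y/2)}\bigr).
\]
The trace of a product is the integral of the product of the symbols against the Liouville measure $\mathrm dw$. Rescaling $w$, we obtain
\[
t^{n_1/2}\psi_{x,t}(Y)\to\varphi_0(xY)\int_{\fg_1}\widehat\varphi_1(x[w,f])e^{iq_Y(w)}\td w
\]
in $C_c^\infty(\fm)$, locally uniformly in $x$. Now apply \eqref{eq:BV} to $\sigma$. The Fourier transform of a restriction to $\fm$ is an integral over $\fm^\perp$. So the required limit is
\[
\int_{L/M}\int_{\fg_1}\int_{\fm^\perp}\int_\fm b\Bigl(x\bigl(f+[w,f]+\nu+\tfrac12[w,[w,f]]+\zeta\bigr)\Bigr)\td\beta_\sigma(\nu)\td\zeta\td w\td x,
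\]
where $\mathrm d\zeta$ is the Fourier dual of $\mathrm dx$. By \eqref{eq:Uaction} this is a $P$-invariant measure on the orbits $P(f+\nu)$. At $f+\nu$ the Kirillov form pairs $\fg_2$ only with $\fl/\fm$, and $\fg_1$ only with itself. On $\fm$ it is the Kirillov form of $\nu$. Hence the measure is $\Ind\beta_\sigma$.
\end{proof}

The next lemma excludes constituents which are too small to be seen in these limits. It uses Borho's growth argument for bimodules (see \cite[Chapter 5]{KL}).

\begin{lemma}\label{lem:Purity}
Every irreducible $\sigma\subset\sigma_f$ satisfies $d(\sigma)\geq d-c$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the space of smooth vectors of $\tau=\Ind_{MU}^P(\sigma\otimes\omega_f)$ with compact support in $L/M$. By Lemma \ref{lem:Estimate}, $\mathcal D\subset\HH^\infty$. Let $\mathcal B$ be the algebra of operators on $\mathcal D$ generated by $\UU(\fp)$ and $z^{-1}$. Consider the bimodule $\mathcal E:=\UU(\fg)\mathcal B$ of maps $\mathcal D\to\HH^\infty$. By \eqref{eq:Relation}, it is a finite sum $\sum_ia_i\mathcal B$.

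The left annihilator $J$ of $\mathcal E$ is a two-sided ideal which kills $\mathcal D$. So $J^*$ maps the $K$-finite vectors of $\pi$ to a submodule orthogonal to $\mathcal D$. This submodule is zero, and thus $J=I$. Choose a finite-dimensional $V\subset\mathcal B$ with $1\in V$ and $\fg a_i\subset\sum_ja_jV$. Then $a\mapsto(aa_i)_i$ embeds the image of $\UU_D(\fg)$ in $\UU(\fg)/I$ into a fixed number of copies of $\sum_ja_jV^D$. Since $z$ is semi-invariant, $V^D\subset z^{-CD}\UU_{C'D}(\fp)$ for suitable integers $C,C'$. The algebra $\UU(\fg)/I$ has growth $D^{2d}$. So it suffices to show
\begin{equation}\label{eq:Growth}
\dim\bigl(\UU_D(\fp)|_{\mathcal D}\bigr)=O(D^{2c+2d(\sigma)}).
\end{equation}

Let $\mathrm{ev}$ be evaluation of sections at $1\in L$. The image of $\UU_D(\fm\oplus\fu)$ in $\sigma\otimes\omega_f$ has dimension $O(D^{n_1+2d(\sigma)})$. By the Poincar\'e--Birkhoff--Witt theorem, $\mathrm{ev}\circ\UU_D(\fp)$ has dimension $O(D^{n_2+n_1+2d(\sigma)})$. Choose a semialgebraic set $\Sigma\subset\Ad(L)$ of dimension $n_2$ which represents all cosets in $L/M$. An element $u\in\UU_D(\fp)$ vanishes on $\mathcal D$ if $\mathrm{ev}\circ(x^{-1}u)=0$ for all $x\in\Sigma$. This expression is a polynomial of degree at most $D$ in the entries of $x^{-1}$. The scalar polynomials of this kind span a space of dimension $O(D^{n_2})$ on $\Sigma$. This gives \eqref{eq:Growth}.
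\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Branching}]
(2) For small $t$ the operators $B_t$ are compact and belong to $\pi(L^1(P))$. As the $\varphi_j$ vary, their ranges span a dense subspace, because $E(\Omega)=1$. Hence $\pi|_P$ is a discrete sum of irreducible representations, and so is each $\sigma_f$.

Choose the $\varphi_j$ with $b\geq0$ and $b(f)>0$. Since $\|B_t\|_1=O(t^{-d})$, Lemma \ref{lem:Trace} shows that every irreducible $\sigma\subset\sigma_f$ has $d(\sigma)\le d-c$. By Lemma \ref{lem:Purity} equality holds. The same bound shows that $\int b\td(\Ind\beta_\sigma)$ is bounded over all finite length $\sigma\subset\sigma_f$. By \eqref{eq:Weyl} and homogeneity, each constituent contributes at least a fixed positive amount. So $\sigma_f$ has finite length.

Lemmas \ref{lem:Estimate} and \ref{lem:Trace} now give
\[
\pr_*\beta_\pi=\sum_{f\in L\backslash\Omega}\Ind\beta_{\sigma_f}.
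\]
The measure $\beta_\pi$ is carried by the open $P_\C$-orbit, where $\pr$ is a finite symplectic covering. Comparing the coefficients of the Liouville measures gives \eqref{eq:Mult} for $\dim M_f\nu=2(d-c)$. For larger orbits both sides vanish.

(3) Here $\dim\OO=2c$, so $P_\C f$ is open in $\OO$ and $d=c$. Thus $\sigma_f$ is finite-dimensional, and $m_{\sigma_f}(0)=\dim\sigma_f$. The set $f+\fu$ lies in the Slodowy slice at $f$, so it meets $\OO$ only in $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Length}]
The case $Q=G$ is trivial. Let $\fq=\fq'\oplus\fc\oplus\fu$, and use induction on $\dim\fg$. The Weyl element of the triple centralizes $\fg'$ and maps $\fu$ to its opposite. So $Q$ is conjugate to its opposite, and Lemma \ref{lem:Necessary} gives one implication.

Suppose $Q_\C$ has an open orbit in $\OO$. By Lemma \ref{lem:Rank} we may assume $\Omega\subset\overline\OO$, and then Theorem \ref{thm:Branching}\,(2) applies. Since $[\fc,f]=\fg_{-2}$, the group $Q$ has finitely many orbits on $\Omega$. So $\pi|_Q$ is a finite sum of representations $\Ind_{(Q\cap M_f)U}^Q(\sigma_f\otimes\omega_f)$. By Mackey's theory it suffices to show that $\sigma_f|_{Q\cap M_f}$ has finite length.

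We have $\fm_f=\fg'\oplus\fc_f$ and $\fq\cap\fm_f=\fq'\oplus\fc_f$, where $\fc_f=\fc\cap\fm_f$. On the identity component, $\sigma_f$ is a finite sum of irreducible outer tensor products $\sigma'\otimes\sigma''$. Let $\nu$ be a point of positive multiplicity for one of them. By \eqref{eq:Mult}, $f+\nu$ lies in the image of the open $P_\C$-orbit in $\OO$. So $Q_\C$ has a dense orbit in $P_\C(f+\nu)$. It is transitive on $P_\C/M_{f,\C}$. By \eqref{eq:Slice}, $Q_\C\cap M_{f,\C}$ has a dense orbit in $M_{f,\C}\nu$. Hence $Q'_\C$ has an open orbit in the nilpotent orbit of $\sigma'$. The induction hypothesis, applied to each simple factor, shows that $\sigma'|_{Q'}$ has finite length.

It remains to show that $\OO$ is spherical if $P_{0,\C}$ has an open orbit. We recall the argument of \cite{Pan}. Complete a real point $f\in\OO$ to a triple $(e,h,f)$, now with arbitrary grading. The parabolic subalgebra $\fg_{\geq0}$ is real, so its complex group also has an open orbit in $\OO$. Therefore the centralizer of $f$ has an open orbit in the big cell $\exp\fg_{<0}$ of the corresponding complex flag variety. The map $u\mapsto u^{-1}f$ shows that the centralizer of the triple has an open orbit in $f+\fg_{\le-3}$, and hence in $\fg_{-4}$. It preserves the non-degenerate quadratic form $\langle X,(\ad e)^4X\rangle$ there, so $\fg_{-4}=0$. The even part of $\fg$ is then $3$-graded, and $h$ is a sum of mutually orthogonal coroots. By Bessel's inequality all eigenvalues of $\ad h$ are at most $4$, and so at most $3$. Thus $(\ad f)^4=0$.
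\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Model}]
We use induction on $\dim\fg$ with $h=\gamma^\vee$. The trivial representation corresponds to $S=\emptyset$, and for several simple factors we take products.

(1) Since $E(\{0\})=0$, we have $\Omega\subset\overline\OO$, and Theorem \ref{thm:Branching}\,(2) applies. Here $\fc\subset\fm_0\oplus\mathfrak a_0$. So on the connected group with Lie algebra $\fg'$, each $\sigma_f$ is a finite sum of irreducible representations $\sigma'$ of Gelfand--Kirillov dimension $d-c$, and $m_{\sigma_f}=\sum m_{\sigma'}$. By the preceding proof their orbits are spherical. By induction each $\sigma'$ has a cascade $S'$ with $d_{S'}=d-c$.

Applying \eqref{eq:Uaction} recursively, we see two facts. The $P_0$-orbit of $\lambda\in\Lambda_S$ in $\fp_0^*=\fg/\fn$ has dimension $2d_S$, and a $P_{0,\C}$-orbit meets at most one of the sets $\Lambda_S$. Choose $\lambda'\in\Lambda_{S'}$ which occurs in $\sigma'$. By induction and \eqref{eq:Mult} there is $\xi\in\OO\cap(f+\lambda'+\fn)$. For dimension reasons $\xi$ lies in the unique open $P_{0,\C}$-orbit. Hence $S'$ depends neither on $\sigma'$ nor on $f$.

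Put $S:=\{\gamma\}\cup S'$. By \eqref{eq:Mackey}, $\pi|_N\cong\int_\Omega^\oplus\sigma_f|_{N'}\otimes\omega_f\td f$. This gives \eqref{eq:N}, and the multiplicity at $\lambda=f+\lambda'$ is
\[
\sum_{\nu\in\lambda'+\fn'}m_{\sigma_f}(\nu)=\sum_{\nu\in\lambda'+\fn'}\ \sum_{\xi\in f+\nu+\fu}m_\pi(\xi)=r(\lambda).
\]
Formula \eqref{eq:Mult} applies here because $\dim M_f\nu\geq2d_{S'}$ for all $\nu\in\lambda'+\fn'$.

(2) The group $M_0A_0$ is transitive on each component of $\Omega$. The stabilizer of $f$ contains the corresponding subgroup for $\fg'$. By induction there are finitely many orbits on $\Lambda_S$. Now apply Mackey's theory to \eqref{eq:N}.

(3) If $n_2=1$, put $\Omega^\circ:=\Omega$. Otherwise let $\Omega^\circ$ be $\Omega$ with a ray removed. Each component of $\Omega^\circ$ is contractible. On it choose a point $f$ and a smooth map $s$ to $M_0A_0$ with $s(\eta)f=\eta$. This identifies $\HH$ with the $L^2$-functions on $\Omega^\circ$ with values in $\sigma_f\otimes L^2(\R^{n_1/2})$. At $\eta$ an element $Y\in\fn$ acts by
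\begin{equation}\label{eq:Naction}
\mathrm d(\sigma_f\otimes\omega_f)\bigl(\Ad(s(\eta))^{-1}Y\bigr).
\end{equation}
Insert the models of the $\sigma'$, using the same choices for all of them. We obtain functions on an open set $\Xi\subset\R^d$ with finitely many components $\Xi_j$, and $\fn$ acts by scalar differential operators.

By induction, a compactly supported smooth function on $\Xi$ is a $P$-smooth vector with compact support in $\Omega$. By Lemma \ref{lem:Estimate} it lies in $\HH^\infty$. Conversely, a $P$-smooth vector is a smooth function on $\Omega^\circ$ with values in the smooth vectors of $\sigma_f\otimes\omega_f$. By induction it is smooth on $\Xi$. Both inclusions are continuous by the closed graph theorem.

Since $\ad\fn$ is nilpotent on $\fg$, it remains to prove the following claim. \emph{A continuous operator $X:C_c^\infty\to C^\infty$ with $(\ad\fn)^jX=0$ is a differential operator of finite order.} By induction on $j$ we may assume that $[Y,X]$ is such an operator for all $Y\in\fn$. Let $\mathcal A$ be the algebra of differential operators $u$ for which $[u,X]$ is a differential operator, always of finite order. It contains $\fn$.

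Suppose $\mathcal A$ contains real scalar functions $\phi=(\phi_1,\dots,\phi_m)$. Then all sufficiently long iterated commutators of $X$ with the $\phi_i$ vanish. Taylor's formula, applied to the kernel of $X$, gives for smooth $F$ the finite sum
\[
[F(\phi),X]=\sum_{\alpha\neq0}\frac1{\alpha!}(\ad\phi)^\alpha(X)\,(\partial^\alpha F)(\phi).
\]
So $F(\phi)\in\mathcal A$. Now $\fg_2$ supplies the coordinates of $\eta$, and hence $\mathcal A\supset C^\infty(\Omega^\circ)$. By \eqref{eq:Naction}, $\mathcal A$ then contains the constant operators $\mathrm d(\sigma_f\otimes\omega_f)(Y)$ for $Y\in\fn$. Those with $Y\in\fg_1$ generate the Weyl algebra of $\R^{n_1/2}$. Subtracting elements of the Weyl algebra, we find $\mathrm d\sigma_f(\fn')\subset\mathcal A$. Repeating this along the cascade shows that $\mathcal A$ contains all coordinates on $\Xi$. So the kernel of $X$ is killed by a power of the ideal of the diagonal, which proves the claim. By skew-symmetry, $\fg$ acts on all of $\HH^\infty$ by the same differential operators.
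\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lagrangian}]
Write the grading as $\fg_{-2}\oplus\fg_0\oplus\fg_2$ and take $y\in\Xi$. The construction of $h'$, $\fu'$, $\fs$, $Y'$ and $Y$ in the proof of Lemma \ref{lem:Rank} uses only this grading. Distinct $L_\C$-orbits in $\overline\fv_\C$ lie in distinct nilpotent orbits \cite{RRS}, so $Y=\Xi$. The element $h'$ defines a parabolic subgroup $P'$ of height two with nilradical $\fu'$, and $\Omega'\subset\OO$. The manifold $\Xi$ is isotropic, and its dimension is $\dim\fg_2^2+\dim\fg_2^1=d$.

Apply Theorem \ref{thm:Branching}\,(3) to $P'$. It shows that \eqref{eq:Peirce} is all of $\HH$ and that $\dim\sigma'_\eta=m_\pi(\eta)$. Since $\fs$ has no compact ideals, it acts trivially on $\sigma'_\eta$. Hence the $\fv$-spectrum of $\pi$ is carried by $Y'$ and has multiplicity $m_\pi$. The imprimitivity theorem for $L\exp\fv$ gives the bundle, together with the actions of $\fv$ and $\fl$.

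Smooth vectors are smooth sections. A smooth section with compact support in $Y'$ is $P'$-smooth, so it lies in $\HH^\infty$ by Lemma \ref{lem:Estimate}. The $L$-translates of $Y'$ cover $\Xi$. Hence all compactly supported smooth sections lie in $\HH^\infty$. Finally, $\fv$ acts by the linear coordinates on $\Xi$, and $(\ad\fv)^3\overline\fv=0$. So $\overline\fv$ acts by differential operators of order at most two.
\end{proof}

\section{Comparison with known models}

In this section we see what the theorems say in some familiar cases.

\medskip\noindent\textbf{The isotropic cone.} Let $G=SO_0(p,q)$ with $p,q\geq3$. The minimal nilpotent orbit meets $\overline\fv=\R^{p-1,q-1}$ in the isotropic cone $C$. For the minimal representation, Theorem \ref{thm:Lagrangian} gives the model on $L^2(C)$ of \cite{KO}. The second order operators representing $\overline\fv$ are the fundamental differential operators of \cite{KM}.

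\medskip\noindent\textbf{The fourth order equation.} The operator $\mathcal P_{\mu,\ell}$ of \cite{HKMM} is obtained, for $(p,q)=(\mu+3,2\ell+4)$, from the radial part of the Casimir operator of $K$ on $C$. By Theorem \ref{thm:Lagrangian}, this Casimir operator is a differential operator of order at most four for every $\pi$ whose orbit meets $\overline\fv$. In each such case the $K$-finite vectors provide a complete orthogonal system of smooth eigensections on $\Xi$.

\medskip\noindent\textbf{Jordan algebras and Jordan pairs.} The models of \cite{VR,DS,HKM,MS} consist of scalar functions on sets of elements of fixed rank in $\overline\fv$. Theorem \ref{thm:Lagrangian} shows that every irreducible unitary representation with the same nilpotent orbit has a vector valued model of this kind. It is scalar exactly when the non-zero multiplicities in the wave front cycle are equal to one.

\medskip\noindent\textbf{Minimal representations.} If $\OO$ contains $\fg(\gamma)\setminus\{0\}$, then $S=\{\gamma\}$ and $d=c$. Formula \eqref{eq:Mackey} then has the form used in \cite{KS,Tor,Fra}. Theorem \ref{thm:Branching}\,(3) identifies the dimension of the inducing representation.

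\medskip\noindent\textbf{Beyond abelian nilradicals.} The split Lie algebra of type $E_8$ has no proper parabolic subalgebra with abelian nilradical. Its non-zero spherical orbits are $A_1$, $2A_1$, $3A_1$ and $4A_1$, with $d=29$, $46$, $56$ and $64$. The condition $d_S=d$ determines the cascades:
\[
29,\qquad 29+17,\qquad 29+17+9+1,\qquad 29+17+9+1+5+1+1+1.
\]
Theorem \ref{thm:Model} gives a Schr\"odinger model for every irreducible unitary representation with one of these four orbits, for the linear group and for its double cover. By Theorem \ref{thm:Length}, all other non-trivial irreducible unitary representations have infinite length on a Borel subgroup.

\end{document}
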